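\documentclass[oneside,english]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Ad}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\iw}{\mathrm{t}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
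\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}

\title[Mass formulas and groups of Lie type]{Mass formulas and the number of wild extensions with Galois group of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Total masses of local Galois representations are expected to be the local factors in the number of extensions of a global field. We prove this over global function fields of characteristic $p$ for finite groups of Lie type in characteristic $p$. The main theorem counts the extensions with a fixed branch locus and fixed local types, with a power saving error term. It yields the Malle--Bhargava principle for groups of all Lie types, ordered by a height coming from the Lang map. For the simple groups $\SL_2(\FF_{2^e})$ and large constant fields, it yields the principle for the ordering by discriminant.
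\end{abstract}

\maketitle

\section{Introduction}

Wood and Yasuda \cite{WY15,WY17} studied weighted counts of wildly ramified local Galois representations and tied them to the geometry of quotient singularities. Such counts were first introduced with a global aim: they should predict how many extensions a global field has. In this paper we prove predictions of this kind for finite groups of Lie type in their defining characteristic.

Let $K$ be a local field with residue field of order $q_K$, let $\Gamma$ be a finite group, and write $S_{K,\Gamma}$ for the set of continuous homomorphisms $G_K\to\Gamma$. A function $\bc$ on this set has the \emph{total mass}
\[
M(K,\Gamma,\bc)=\frac1{\sharp\Gamma}\sum_{\rho\in S_{K,\Gamma}}q_K^{-\bc(\rho)}.
\]
Now let $F$ be a global function field with constant field $k=\FF_q$ of characteristic $p$. We call $\rho:G_F\to\Gamma$ \emph{regular} if it is surjective on $G_{F\bar k}$. Given $\bc$ at every place $x$, put
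\[
N(d)=\frac1{\sharp\Gamma}\,\sharp\Bigl\{\rho:G_F\to\Gamma\text{ regular}\Bigm|\sum_x\bc(\rho|_{G_{F_x}})\deg x=d\Bigr\}.
\]
The \emph{Malle--Bhargava principle} \cite{Mal04,Bha07,Ked07} says that, in favourable cases, $N(d)$ is close to the coefficient $z_d$ of the Euler product
\begin{equation}\label{eq:euler}
\prod_xM(F_x,\Gamma,s\bc)=\sum_{d\ge0}z_d\,q^{-ds}.
\end{equation}
Darda and Yasuda \cite{DY25a} have conjectured the order of magnitude of such counts when wild ramification is allowed. The question behind this paper is: \emph{for which groups of order divisible by $p$ can the principle be proved?}

The tame case over $\FF_q(t)$ was settled for large $q$ by Landesman--Levy \cite{LL25} and Santens \cite{San25}, through the topology of Hurwitz spaces. In the wild case, there are asymptotic formulas for abelian $p$-groups (see \cite{Lag15,DY25b}), for certain $p$-groups of class two \cite{GS25}, and for $S_n$ with $n\le5$ \cite{BSW15}. Local counts for some metacyclic groups appear in \cite{Seg26,TY26}. The only non-solvable group in this list of wild cases is $S_5$.

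We take for $\Gamma$ the group of fixed points of a Steinberg endomorphism $\sigma$ of a simply connected simple group $H$ in characteristic $p$. Examples are $\SL_n(Q)$, $\mathrm{SU}_n(Q)$, $E_8(Q)$ and the Suzuki groups. To $\rho\in S_{K,\Gamma}$ and a dominant coweight $\mu$ we attach the number $n_\mu(\rho)$ of integral models of $\rho$ of type $\mu$. These numbers satisfy a mass formula
\[
\frac1{\sharp\Gamma}\sum_{\rho\in S_{K,\Gamma}}n_\mu(\rho)=P_\mu(q_K)
\]
with an explicit polynomial $P_\mu$. Our main result, Theorem \ref{thm:main}, says that for every $F$ and every collection $(\mu_x)$, almost all zero,
\begin{equation}\label{eq:intro}
\frac1{\sharp\Gamma}\sum_{\rho\text{ regular}}\ \prod_xn_{\mu_x}(\rho|_{G_{F_x}})=V+O(V^{1-\delta}),\qquad V=\prod_xP_{\mu_x}(q_x).
\end{equation}
One may also prescribe $\rho$ arbitrarily at finitely many places. There is no averaging over the branch locus here, and $q$ need not be large. The formula applies, for instance, to extensions ramified at a single given place.

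We deduce the Malle--Bhargava principle in the form
\begin{equation}\label{eq:MB}
N(d)=z_d+O(q^{(a-\delta)d})=C(d)\,q^{ad}+O(q^{(a-\delta)d}),
\end{equation}
where $C(d)$ is periodic and its mean is an explicit positive multiple of the Euler product $\prod_x(1-q_x^{-1})M(F_x,\Gamma,a\bc)$. We do so in two situations.
\begin{itemize}
\item The group $\Gamma$ is of any Lie type with parameter $Q>3$, the field $F$ is any function field over which $\Gamma$ is constant, and $\bc$ is the size of the smallest model (Theorem \ref{thm:lie}).
\item The group is $\Gamma=\SL_2(\FF_{2^e})$ with $e\ge3$, the constant field is large in terms of $e$, and $\bc$ is the \emph{discriminant} exponent (Theorem \ref{thm:disc}). This is the wild form of Malle's conjecture, with Bhargava's constant, for an infinite family of simple groups.
\end{itemize}

The proof parametrizes $\Gamma$-extensions by the Lang map, as was done by Nori \cite{Nor94} to construct covers and in \cite{GS25,Seg26} to count them. The left side of \eqref{eq:intro} then becomes the integral of a Hecke kernel along the graph of $\sigma$ in $H(F)\backslash H(\Ad)$. Away from the cusp we use equidistribution of Hecke points, a method taken from \cite{COU01,GMO08}. In the cusp this fails, because $\sigma$ pushes points still deeper. As in the work of Davenport and Heilbronn \cite{DH71}, the cusp consists mostly of non-surjective representations. We prove this for all types at once, by applying the Gindikin--Karpelevich formula to each Bruhat cell at an exponent depending on the cell.

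Section \ref{sec:local} contains the local theory, and Section \ref{sec:global} proves \eqref{eq:intro}. In Section \ref{sec:euler} we sum over branch loci. Section \ref{sec:examples} treats the two cases of \eqref{eq:MB}. The last section lists what remains open.

\subsection{Convention and notation}

A \emph{local field} is a field $K=k'((\varpi))$ with $k'/k$ finite. Its integer ring is $\cO_K$, and $\ord$ is the valuation on $\bar K$ with $\ord\varpi=1$. For a place $x$ of $F$, we write $F_x$, $\cO_x$ and $q_x=q^{\deg x}$ as usual, and $\Ad$ is the ring of adeles. The centralizer of the image of $\rho$ is denoted by $\Aut(\rho)$. The \emph{mass} of a conjugation-invariant subset of $S_{K,\Gamma}$ is its cardinality divided by $\sharp\Gamma$. The exponents $A,\delta,A_i,\delta_i$ are positive and depend only on the pair $(H,\sigma)$ below. Implied constants depend only on $(H,\sigma)$ in local statements, and also on $F$ in global ones.

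\section{Local masses for groups of Lie type}\label{sec:local}

\subsection{The Lang map}

Let $H$ be a split semisimple group over $\FF_p$, with Borel subgroup $B=TU$, Weyl group $W$ and simple roots $\alpha_i$ ($i\in I$). Let $\lambda$ be half the sum of the positive roots. Let $\sigma$ be a Steinberg endomorphism of $H$ over $\FF_p$ which preserves $B$ and $T$ and has zero differential \cite{Ste68}. Then
\[
\sigma^*\alpha_i=p^{n_i}\alpha_{i'},\qquad n_i\ge1,
\]
for a permutation $i\mapsto i'$ of $I$. We put $\Gamma=H(\bar k)^\sigma$ and always assume $\Gamma\subset H(k)$. We work in one of two cases.
\begin{enumerate}
\item[(I)] The group $H$ is almost simple and simply connected. Then $\sigma$ acts on real coweights as $Q$ times an isometry, for a real number $Q>1$.
\item[(II)] We have $p=2$, $H=\PGL_2^{\,e}$ and $\sigma(g_1,\dots,g_e)=(g_2^{(2)},\dots,g_e^{(2)},g_1^{(2)})$, where $g^{(2)}$ is obtained by squaring the entries. Then $\Gamma\cong\PGL_2(\FF_{2^e})=\SL_2(\FF_{2^e})$.
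\end{enumerate}
Every finite simple group of Lie type, other than the Tits group, is the quotient of a group $\Gamma$ in case (I) by its center. We call a dominant coweight \emph{balanced} if we are in case (I), or if we are in case (II) and its $e$ components are equal.

Let $E$ be $F$ or a local field. For $b\in H(E)$, choose $h\in H(E^{\mathrm{sep}})$ with $h^{-1}\sigma(h)=b$, and put $\rho_b(\gamma)=h\,\gamma(h)^{-1}\in\Gamma$ for $\gamma\in G_E$. The group $H(E)$ acts on itself by \emph{$\sigma$-conjugation}, $b\mapsto g^{-1}b\,\sigma(g)$.

\begin{lem}\label{lem:lang}
The map $b\mapsto\rho_b$ is a bijection from $\sigma$-conjugacy classes in $H(E)$ to conjugacy classes of continuous homomorphisms $G_E\to\Gamma$. The stabilizer of $b$ is isomorphic to $\Aut(\rho_b)$. If $b$ lies in a proper $\sigma$-stable standard parabolic subgroup, then $\rho_b$ is not surjective.
\end{lem}

\begin{proof}
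The Lang map $h\mapsto h^{-1}\sigma(h)$ is a $\Gamma$-torsor. Hence the classes correspond to the kernel of $H^1(E,\Gamma)\to H^1(E,H)$, with the stated stabilizers. A simply connected semisimple group has trivial $H^1$ over $E$ \cite{BT87,Har75}. This settles case (I), and also case (II), because there $\Gamma$ lifts to $\SL_2^{\,e}$. If $b$ lies in a parabolic subgroup $P$ as in the statement, we may take $h$ in $P$. The image of $\rho_b$ is then in $P^\sigma$, which misses the non-trivial fixed points in the opposite unipotent radical.
\end{proof}

\subsection{A mass formula}

Let $K$ be a local field. We give $H(\cO_K)$ volume one and denote its congruence subgroups by $H_N$, $N\ge1$. For a dominant coweight $\mu$, put $C_\mu=H(\cO_K)\mu(\varpi)H(\cO_K)$. By \cite{Mac71}, its volume is
\[
P_\mu(q_K)=q_K^{\langle2\lambda,\mu\rangle}\,W(q_K^{-1})/W_\mu(q_K^{-1}),
\]
where $W(\cdot)$ and $W_\mu(\cdot)$ are the Poincar\'e polynomials of $W$ and of the stabilizer of $\mu$. The last ratio is $1+O(q_K^{-1})$ and lies between $1$ and $\sharp W$.

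\begin{lem}\label{lem:level}
Let $b\in C_\mu$, and let $n$ be the maximum of $\langle\alpha,\mu\rangle$ over all roots. For $N>n$, the map $h\mapsto h^{-1}b\,\sigma(h)$ is a measure-preserving bijection $H_N\to H_Nb$. The intersection of any $\sigma$-conjugacy class with $C_\mu$ is bi-invariant under $H_{2n+1}$.
\end{lem}

\begin{proof}
Conjugation by $b$ maps $H_{M+n}$ into $H_M$ for $M\ge1$. Since $\sigma$ factors through the Frobenius, $\sigma(H_M)\subset H_{pM}$. So the homomorphism $\psi(h)=b\,\sigma(h)b^{-1}$ maps $H_M$ into $H_{M+1}$ for all $M\ge N$. It has no non-trivial fixed point on $H_N/H_M$. Therefore $h\mapsto h^{-1}\psi(h)$ is injective, hence bijective, on each of these finite groups. This gives the first assertion. The second follows because $bH_{2n+1}\subset H_{n+1}b$.
\end{proof}

\begin{defn}
For $\rho=\rho_b\in S_{K,\Gamma}$ and a non-negative function $\Phi$ on $H(K)$, put
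\[
O_\rho(\Phi)=\int_{H(K)}\Phi(g^{-1}b\,\sigma(g))\,dg,\qquad n_\mu(\rho)=O_\rho(\one_{C_\mu}).
\]
Thus $n_\mu(\rho)$ is the number of cosets $gH(\cO_K)$ with $g^{-1}b\,\sigma(g)\in C_\mu$. We call them the \emph{models of $\rho$ of type $\mu$}. The \emph{height} of $\rho$ is
\[
\bh(\rho)=\min\{\langle\lambda,\mu\rangle\mid n_\mu(\rho)>0\}.
\]
\end{defn}

For $\SL_n$, a model is a lattice in the \'etale $\varphi$-module of $\rho$, and its type is the list of elementary divisors of $\varphi$. Models are thus an equal characteristic version of points on Kisin varieties \cite{PR09}.

\begin{prop}\label{prop:mass}
For measurable $\Phi\ge0$ we have
\[
\frac1{\sharp\Gamma}\sum_{\rho\in S_{K,\Gamma}}O_\rho(\Phi)=\int_{H(K)}\Phi,\qquad\text{and so}\qquad\frac1{\sharp\Gamma}\sum_{\rho\in S_{K,\Gamma}}n_\mu(\rho)=P_\mu(q_K).
\]
Moreover, $n_0(\rho)$ is $1$ if $\rho$ is unramified and $0$ otherwise.
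\end{prop}

\begin{proof}
By Lemma \ref{lem:level}, each $\sigma$-conjugacy class is open, and $g\mapsto g^{-1}b\,\sigma(g)$ is locally measure-preserving. Its fibers have $\sharp\Aut(\rho_b)$ elements. So the integral of $\Phi$ over the class of $b$ is $O_{\rho_b}(\Phi)/\sharp\Aut(\rho_b)$. Summing over the classes proves the formula. By Lang's theorem over the residue field, every unramified $\rho$ has a model of type $0$. The unramified representations have mass $1=P_0(q_K)$, so there are no further models of type $0$.
\end{proof}

\subsection{Simple ramification}

In case (I), let $\theta$ be the highest root. Then $\theta^\vee$ is a shortest non-zero coweight. It is also the smallest non-zero dominant coweight in the dominance order. We have $\langle\lambda,\theta^\vee\rangle=h^\vee-1$, where $h^\vee$ is the dual Coxeter number. We call $\rho$ \emph{simply ramified} if $n_{\theta^\vee}(\rho)>0$.

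\begin{lem}\label{lem:unique}
In case (I), if $Q>3$, then $n_0(\rho)+n_{\theta^\vee}(\rho)\le1$ for all $\rho$.
\end{lem}

\begin{proof}
For $g\in C_\mu$, let $\ell(g)$ be the Euclidean length of $\mu$. This is the distance by which $g$ moves the base point of the Bruhat--Tits building. So $\ell$ is symmetric and subadditive, and $\ell(\sigma(g))=Q\,\ell(g)$. Suppose that $b$ and $b'=g^{-1}b\,\sigma(g)$ both lie in $C_0\cup C_{\theta^\vee}$. From $\sigma(g)=b^{-1}gb'$ we get $(Q-1)\ell(g)\le2\|\theta^\vee\|$. Hence $\ell(g)<\|\theta^\vee\|$, and $g\in H(\cO_K)$.
\end{proof}

\section{Extensions with a given branch locus}\label{sec:global}

\subsection{The main theorem}

Let $R$ be a finite set of places of $F$, and let $\rho_x\in S_{F_x,\Gamma}$ for $x\in R$. For $x\notin R$, let $\mu_x$ be a balanced coweight, zero for almost all $x$. Put
\[
V=\prod_{x\notin R}P_{\mu_x}(q_x),\qquad L=\prod_{x\in R}q_x^{1+\bh(\rho_x)}.
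\]

\begin{thm}\label{thm:main}
There are $A,\delta>0$, depending only on $(H,\sigma)$, such that
\[
\frac1{\sharp\Gamma}\sum_\rho\ \prod_{x\notin R}n_{\mu_x}(\rho|_{G_{F_x}})=V\prod_{x\in R}\frac1{\sharp\Aut(\rho_x)}+O(L^AV^{1-\delta}).
\]
The sum is over the regular $\rho:G_F\to\Gamma$ whose restriction at each $x\in R$ is conjugate to $\rho_x$.
\end{thm}

The following consequences are immediate from Proposition \ref{prop:mass} and Lemma \ref{lem:unique}.

\begin{cor}\leavevmode
\begin{enumerate}
\item For any place $y\notin R$, there is a regular $\Gamma$-extension of $F$ which has the prescribed completions at $R$ and is unramified outside $R\cup\{y\}$.
\item Suppose that we are in case (I) with $Q>3$, and let $\Sigma$ be a finite set of places. The number of regular $\rho$ which are simply ramified on $\Sigma$ and unramified elsewhere is
\[
\sharp\Gamma\cdot\prod_{x\in\Sigma}P_{\theta^\vee}(q_x)\cdot\bigl(1+O(q^{-\delta\deg\Sigma})\bigr).
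\]
\end{enumerate}
\end{cor}

For the affine line, the existence of covers as in (1) goes back to Nori \cite{Nor94}. The rest of this section proves the theorem. Write $[G]=G(F)\backslash G(\Ad)$ for a group $G$, and put $\bK=\prod_xH(\cO_x)$, of volume one.

\subsection{A spectral gap}

In case (I), let $\mathcal X$ consist of the constant function $1$ on $[H]$. In case (II), let it consist of the functions $\prod_i\chi_i(\det g_i)$, where the $\chi_i$ are idele class characters with $\chi_i^2=1$. In both cases $\chi\circ\sigma=1$ for all $\chi\in\mathcal X$. Let $L^2_0\subset L^2([H])$ be the orthogonal complement of $\mathcal X$. We write $\pi$ for the action of $H(\Ad)$ by right translation.

We use three known results.
\begin{enumerate}
\item[(a)] For $G=\SL_2$ or $\PGL_2$, the orthogonal complement of the characters in $L^2([G])$ is a tempered representation of each $G(F_x)$. This is Drinfeld's theorem \cite{Dri88} together with the theory of Eisenstein series.
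\item[(b)] Let $v_1,v_2$ be unit vectors in a tempered representation of $G(F_x)$, whose $G(\cO_x)$-spans have dimensions $d_1,d_2$. If $g$ moves the base point of the tree by $n$, then $|\langle gv_1,v_2\rangle|\le(d_1d_2)^{1/2}(n+1)q_x^{-n/2}$ \cite{CHH88}.
\item[(c)] In case (I), the matrix coefficients of $H(F_x)$ on $L_0^2$ vanish at infinity. This is the theorem of Howe and Moore \cite{HM79}, since strong approximation shows that $L^2_0$ has no non-zero $H(F_x)$-fixed vector.
\end{enumerate}

\begin{lem}\label{lem:gap}
There is $\delta_1>0$ such that $\prod_{x\notin R}\pi(\one_{C_{\mu_x}})$ has norm $O(V^{1-\delta_1})$ on $L_0^2$.
\end{lem}

\begin{proof}
Let $\mu\ne0$ be balanced, and let $v_1,v_2\in L^2_0$ be unit vectors fixed by $H(\cO_x)$. It suffices to prove
\begin{equation}\label{eq:coef}
|\langle\pi(\mu(\varpi_x))v_1,v_2\rangle|\ll P_\mu(q_x)^{-2\delta_1}.
\end{equation}
Indeed, operator norms are submultiplicative, and the implied constant is at most $q_x^{\delta_1}$ for all but finitely many $x$.

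In case (II), $L^2_0$ is an orthogonal sum of tensor products in which at least one factor is tempered. So \eqref{eq:coef} follows from (a) and (b).

In case (I) we use the restriction argument of Burger and Sarnak \cite{BS91}. Let $G\cong\SL_2$ be the subgroup attached to $\theta$. Let $f$ be a locally constant function of compact support on $[H]$, and choose $y\ne x$ such that $f$ is fixed by $H(\cO_y)$. For $l\in G(F_x)$, average the function $g\mapsto f(gl)\overline{f(g)}$ over $C_\nu\subset H(F_y)$, and let $\nu\to\infty$. By (c), the averages tend weakly to the constant $\langle\pi(l)f,f\rangle/\vol[H]$. They are uniformly bounded and invariant under one open subgroup, so they converge pointwise. Integrating over $[G]$, we find that $l\mapsto\langle\pi(l)f,f\rangle$ is a limit of averages of positive definite matrix coefficients of $L^2([G])$. Thus $L^2([H])$ is weakly contained in $L^2([G])$ as a representation of $G(F_x)$. The trivial representation is isolated from the tempered ones, and by (c) it does not occur in $L_0^2$. By (a), $L_0^2$ is tempered for $G(F_x)$.

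Write $\mu=m\theta^\vee+\mu'$ with $\langle\theta,\mu'\rangle\in\{0,1\}$. We have $m\ge1$, since $\mu\ge\theta^\vee$. The vector $\pi(\mu'(\varpi_x))v_1$ is fixed by an Iwahori subgroup of $G(\cO_x)$. By (b), the left side of \eqref{eq:coef} is at most
\[
(q_x+1)^{1/2}(2m+1)q_x^{-m}\ll q_x^{-m/3}.
\]
Since $\langle\alpha,\mu\rangle\le3m$ for every root $\alpha$, this proves \eqref{eq:coef}.
\end{proof}

\subsection{The bulk}

For $t\in T(\Ad)$ and a real weight $\chi$, define $|t|^\chi$ by linearity from the idele norm. Put $\|t\|=|t|^{2\lambda}$. Fix a place $\infty$, and let $T^+$ be the set of elements $\nu(\varpi_\infty^{-1})$ with $\nu$ dominant. For a bounded set $\mathcal F\subset B(\Ad)$, the sets $t^{-1}\mathcal Ft$ with $t\in T^+$ are uniformly bounded. Harder's reduction theory \cite{Har69} therefore gives a compact set $\Omega=\bK\Omega\bK$ such that the images of the sets $t\Omega$, $t\in T^+$, cover $[H]$. For $Y\ge1$, let $X_Y$ be the union of these images over $\|t\|\le Y$.

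\begin{lem}\label{lem:vol}
The image of $t\Omega$ in $[H]$ has volume $O(\|t\|^{-1})$. Hence $\vol([H]\setminus X_Y)\ll Y^{-1/2}$. There is $A_1$ such that the image of $g\bK$ has volume $\gg\|t\|^{-A_1}$ for all $g\in t\Omega\cup\sigma(t\Omega)$.
\end{lem}

\begin{proof}
The image of $g\bK$ has volume $1/\sharp(H(F)\cap g\bK g^{-1})$. For $g=t$, this finite group contains $U(F)\cap t\bK t^{-1}$. The order of the latter is $\gg\vol(U(\Ad)\cap t\bK t^{-1})\gg\|t\|$, because $[U]$ is compact. As $\Omega$ is a finite union of cosets $\bK\omega$, the first bound follows. The second follows by summation over $t$. For the last bound, fix a faithful representation of $H$. The matrix entries of elements of $H(F)\cap g\bK g^{-1}$ have poles bounded by a divisor of degree $A'\log_q\|t\|+O(1)$, where $A'$ depends only on $(H,\sigma)$.
\end{proof}

\begin{prop}\label{prop:bulk}
Let $\Phi=\prod_x\Phi_x\ge0$ have compact support and be bi-invariant under an open normal subgroup $\bK'\subset\bK$ of index $\iota$. Suppose that $\Phi_x=\one_{C_{\mu_x}}$ whenever $x\notin R$ and $\mu_x\neq0$. Then
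\[
\int_{X_Y}\sum_{b\in H(F)}\Phi(g^{-1}b\,\sigma(g))\,dg=\Bigl(1+O\bigl(\iota Y^{-1/2}+\iota Y^{A_1}V^{-\delta_1}\bigr)\Bigr)\int_{H(\Ad)}\Phi.
\]
\end{prop}

\begin{proof}
Let $e_g$ be the characteristic function of the image of $g\bK'$ in $[H]$, divided by its volume. Then
\[
\sum_b\Phi(g^{-1}bh)=\langle\pi(\Phi)e_h,e_g\rangle.
\]
Take $g\in t\Omega$ with $\|t\|\le Y$, and $h=\sigma(g)$. Lemma \ref{lem:vol} gives $\|e_g\|\,\|e_h\|\ll\iota Y^{A_1}$. By Lemma \ref{lem:gap}, the components of $e_g$ and $e_h$ in $L_0^2$ contribute $O(\iota Y^{A_1}V^{-\delta_1}\int\Phi)$. Since $\chi(h)=1$ for $\chi\in\mathcal X$, the other components contribute
\[
\frac1{\vol[H]}\sum_\chi\chi(g)\int_{H(\Ad)}\Phi\chi,
\]
where $\chi$ runs over the $O(\iota)$ elements of $\mathcal X$ which are trivial on $\bK'$. Finally, $\int_{X_Y}\chi$ is $\vol[H]+O(Y^{-1/2})$ for $\chi=1$, and $O(Y^{-1/2})$ otherwise.
\end{proof}

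\subsection{The cusp}

\begin{prop}\label{prop:cusp}
There is $\delta_2>0$ such that, for every double coset $\cB$ of $\bK$ in $H(\Ad)$ and every $\epsilon>0$,
\[
\int_{[H]\setminus X_Y}\sharp\{b\in H(F)\mid\rho_b\text{ is surjective},\ g^{-1}b\,\sigma(g)\in\cB\}\,dg\ll_\epsilon(\vol\cB)^{1+\epsilon}\,Y^{-\delta_2}.
\]
\end{prop}

\begin{proof}
We may assume that $\epsilon$ is small. For $w\in W$, let $J\subset I$ be the set of indices in a reduced word for $w$. By Lemma \ref{lem:lang}, we need only consider the cells $B\dot wB$ for which $J$ meets every orbit of $i\mapsto i'$. Fix such a $w$. Let $U_w\subset U$ be generated by the root groups with $\alpha>0$ and $w\alpha<0$. For $t\in T^+$, put $t'=\sigma(t)\in T^+$ and
\[
N_w(t)=\sharp\{b\in B(F)\dot wU_w(F)\mid t^{-1}bt'\in\Omega\,\cB\,\sigma(\Omega)^{-1}\}.
\]
By Lemma \ref{lem:vol}, it suffices to show
\begin{equation}\label{eq:goal}
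\|t\|^{-1}N_w(t)\ll_\epsilon(\vol\cB)^{1+\epsilon}\,\|t\|^{-2\delta_2}.
\end{equation}

\emph{Step 1: replacing the count by an integral.} Let $T(\Ad)^1$ be the open subgroup of $T(\Ad)$ on which all the functions $|\cdot|^\chi$ are trivial. Multiply each $b$ on the left by a bounded fundamental domain for $U(\Ad)T(\Ad)^1/B(F)$, and on the right by one for $[U_w]$. The resulting sets are disjoint. The two domains stay bounded under conjugation by $t^{-1}$ and $t'^{-1}$. Hence, with $\cB'=\Omega'\cB\Omega'$ for a fixed compact set $\Omega'=\bK\Omega'\bK$,
\[
N_w(t)\ll\int_{U(\Ad)\times T(\Ad)^1\times U_w(\Ad)}\one_{\cB'}(t^{-1}u\tau\dot wu't')\,du\,d\tau\,du'.
\]
Note that $\vol\cB'\ll\vol\cB$. Replace $u$ by $tut^{-1}$ and $u'$ by $t'u't'^{-1}$. The Jacobians are $|t|^{2\lambda}$ and $|t'|^{\lambda-w^{-1}\lambda}$. The torus variable now runs over $t^{-1}w(t')T(\Ad)^1$. On this coset, $|\tau|^{\lambda+s}=|t|^{-\lambda-s}|t'|^{w^{-1}(\lambda+s)}$ for any real weight $s$. Extending the integral to all of $T(\Ad)$, we obtain
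\[
\|t\|^{-1}N_w(t)\ll|t|^{-\lambda-s}|t'|^{\lambda+w^{-1}s}\int\one_{\cB'}(u\tau\dot wu')\,|\tau|^{-\lambda-s}\,du\,d\tau\,du'.
\]
Write $\iw(g)$ for the torus part of $g$ in the decomposition $H(\Ad)=U(\Ad)T(\Ad)\bK$. The Haar measure is $|\tau|^{-2\lambda}du\,d\tau\,dk$ in these coordinates. Decomposing $\dot wu'$, we see that the last integral is $I_1(s)I_2(s)$, where
\[
I_1(s)=\int_{U_w(\Ad)}|\iw(\dot wu')|^{\lambda+s}\,du',\qquad I_2(s)=\int_{\cB'}|\iw(g)|^{\lambda-s}\,dg.
\]
By the Gindikin--Karpelevich formula \cite{Lan71}, $I_1(s)$ is finite if $\langle s,\alpha^\vee\rangle>1$ for all $\alpha>0$ with $w^{-1}\alpha<0$. The function $I_2$ is a Satake transform, so it is $W$-invariant, and $I_2(\lambda)=\vol\cB'$. By H\"older's inequality, $I_2(s)\le\vol\cB'$ on the convex hull of $W\lambda$.

\emph{Step 2: the choice of $s$.} Let $m(i)$ be the least number of applications of $i\mapsto i'$ which takes $i$ into $J$. Put $r=(2\,\sharp I\max_ip^{n_i})^{-1}$ and
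\[
\eta=\sum_{i\notin J}r^{m(i)}\alpha_i,\qquad s=w\bigl(\eta-(1+\epsilon)\lambda\bigr).
\]
If $\alpha>0$ and $w^{-1}\alpha<0$, then $\gamma=-w^{-1}\alpha$ is a positive root supported on $J$. So $\langle\eta,\gamma^\vee\rangle\le0$, and
\[
\langle s,\alpha^\vee\rangle=\langle(1+\epsilon)\lambda-\eta,\gamma^\vee\rangle\ge1+\epsilon.
\]
Thus $I_1(s)\ll_\epsilon1$.

The weight $\lambda-\eta$ is a convex combination of $\lambda$ and its simple reflections $\lambda-\alpha_i$. Since $-\lambda\in W\lambda$, it follows that $s+\epsilon w\lambda$ is in the convex hull of $W\lambda$. On a double coset $C_\mu$, the valuation of $\iw(g)$ lies in the convex hull of $W\mu$. This shows that $|\iw(g)|^{w\lambda}\le\vol\cB'$ for $g\in\cB'$. Therefore $I_2(s)\le(\vol\cB')^{1+\epsilon}$.

It remains to estimate
\[
|t|^{-\lambda-s}|t'|^{\lambda+w^{-1}s}=|t|^{-\xi+\epsilon(w\lambda-\sigma^*\lambda)},\qquad\xi=\lambda-w\lambda+w\eta-\sigma^*\eta.
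\]
We compare weights by their coefficients in the simple roots. We have $\lambda-w\lambda\ge\sum_{j\in J}\alpha_j$, and $w\alpha_i\ge\alpha_i$ for $i\notin J$. Since $m(i')=m(i)-1$ for $i\notin J$, we also have $\sigma^*\eta\le\frac12\sum_{i\in I}r^{m(i)}\alpha_i$. Hence
\[
\xi\ge\tfrac12\sum_{i\in I}r^{m(i)}\alpha_i.
\]
All these coefficients are positive, and \eqref{eq:goal} follows for small $\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

For $x\in R$, choose $\mu_x$ with $n_{\mu_x}(\rho_x)>0$ and $\langle\lambda,\mu_x\rangle=\bh(\rho_x)$. Let $\Phi_x$ be the characteristic function of $\{b\in C_{\mu_x}\mid\rho_b\text{ is conjugate to }\rho_x\}$, divided by $n_{\mu_x}(\rho_x)$. Then $O_\rho(\Phi_x)$ is $1$ on the class of $\rho_x$ and $0$ elsewhere, and $\int\Phi_x=1/\sharp\Aut(\rho_x)$. For $x\notin R$, put $\Phi_x=\one_{C_{\mu_x}}$. The integral of $\Phi=\prod_x\Phi_x$ is the main term of the theorem. By Lemma \ref{lem:lang} and unfolding, the left side of the theorem is
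\begin{equation}\label{eq:unfold}
\int_{[H]}\ \sum_{b\in H(F),\ \rho_b\text{ regular}}\Phi(g^{-1}b\,\sigma(g))\,dg.
\end{equation}

By Lemma \ref{lem:level}, there is $A_2$ such that $\Phi$ is as in Proposition \ref{prop:bulk} with $\iota\le L^{A_2}$. After enlarging $A_2$, we also have $\Phi\le\one_\cB$ for a double coset $\cB$ of volume at most $L^{A_2}V$. Take $Y=V^{\delta_1/(2A_1)}$. The relative error in Proposition \ref{prop:bulk} is then $O(\iota V^{-\delta_3})$ for some $0<\delta_3\le1$. Proposition \ref{prop:cusp}, with $\epsilon$ small, shows that $[H]\setminus X_Y$ contributes $O(L^AV^{1-\delta})$ to \eqref{eq:unfold}.

It remains to bound the contribution of the non-regular $\rho_b$ to the integral over $X_Y$. Let $\mathfrak m$ be the measure on classes of representations given by
\[
\mathfrak m(E)=\int_{X_Y}\sum_{\rho_b\in E}\Phi(g^{-1}b\,\sigma(g))\,dg.
\]
Put $\delta_4=\delta_3/(4\dim H)$, and let $n$ be the least positive multiple of $\sharp\Gamma$ with $q^n\ge LV^{\delta_4}$. Let $\cP$ be the set of places $y\notin R$ of degree $n$ with $\mu_y=0$. At most $1/\delta_4$ places of degree $n$ are excluded. If $LV$ is bounded, there is nothing left to prove. So we may assume $\sharp\cP\gg q^{n/2}\ge V^{\delta_4/2}$.

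Fix a conjugacy class $\mathfrak c\subset\Gamma$, and put $\vartheta=\sharp\mathfrak c/\sharp\Gamma$. For $y\in\cP$, let $E_y$ be the event that the Frobenius at $y$ lies in $\mathfrak c$. Imposing $E_y$ amounts to replacing $H(\cO_y)$ by a subset of it. This subset has volume $\vartheta$ by Proposition \ref{prop:mass}. It is bi-invariant under the first congruence subgroup by Lemma \ref{lem:level}. So Proposition \ref{prop:bulk} gives, for $y\ne y'$,
\[
\mathfrak m(E_y)=(\vartheta+O(\mathcal E))\textstyle\int\Phi,\qquad\mathfrak m(E_y\cap E_{y'})=(\vartheta^2+O(\mathcal E))\int\Phi,
\]
where $\mathcal E=L^{A_2}q^{2n\dim H}V^{-\delta_3}\ll L^{A_2+2\dim H}V^{-\delta_3/2}$. By Chebyshev's inequality, the set on which no $E_y$ occurs has measure $O((1/\sharp\cP+\mathcal E)V)=O(L^AV^{1-\delta})$.

Suppose finally that every class $\mathfrak c$ contains the Frobenius of $\rho$ at some $y\in\cP$. Since $\sharp\Gamma$ divides $n$, these elements lie in $\rho(G_{F\bar k})$. A subgroup which meets every conjugacy class is the whole group, so $\rho$ is regular. \qed

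\section{Euler products of total masses}\label{sec:euler}

A \emph{counting function} $\bc$ consists of conjugation-invariant functions $S_{K,\Gamma}\to\ZZ_{\ge0}$, one for each local field $K$, which vanish exactly on the unramified representations. Fix a balanced coweight $\mu_0\ne0$ and an integer $d_0\ge1$. Put
\[
a=\frac{\langle2\lambda,\mu_0\rangle+1}{d_0},\qquad\epsilon_j(\rho)=\one_{\bc(\rho)=j}-\one_{j=d_0}\,n_{\mu_0}(\rho)\quad(j\ge1).
\]
By Proposition \ref{prop:mass}, we have an identity of polynomials in $z$:
\begin{equation}\label{eq:expand}
z^{\bc(\rho)}=n_0(\rho)+n_{\mu_0}(\rho)z^{d_0}+\sum_{j\ge1}\epsilon_j(\rho)z^j.
\end{equation}

\begin{defn}
We say that $\bc$ is \emph{modelled on} $(\mu_0,d_0)$ if there are $A_0,\delta_0>0$ such that, for all $K$ and $j$,
\begin{enumerate}
\item[(C1)] $\sum_{\rho\in S_{K,\Gamma}}|\epsilon_j(\rho)|\ll j^{A_0}q_K^{(a-\delta_0)j-1-\delta_0}$;
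\item[(C2)] $\epsilon_j(\rho)\ne0$ implies $\bh(\rho)\le j$.
\end{enumerate}
\end{defn}

We assume this for the rest of the section. Let $g_F$ and $h_F$ be the genus and the class number of $F$.

\begin{lem}\label{lem:euler}
The coefficients of \eqref{eq:euler} satisfy $z_d=C(d)q^{ad}+O(q^{(a-\delta)d})$. Here $C(d)$ depends only on $d$ modulo $d_0$, and
\begin{equation}\label{eq:const}
\sum_{d\bmod d_0}C(d)=\frac{h_Fq^{1-g_F}}{q-1}\prod_x(1-q_x^{-1})\,M(F_x,\Gamma,a\bc)>0.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:expand}, Proposition \ref{prop:mass} and (C1), the product \eqref{eq:euler} equals $\zeta_F(d_0s-ad_0+1)$ times an Euler product which converges absolutely in a half plane $\mathrm{Re}\,s>a-2\delta$. As a function of $q^{-s}$, it has at most simple poles at the $d_0$ points with $q^{-d_0s}=q^{-d_0a}$. The lemma follows from Cauchy's formula, and \eqref{eq:const} comes from the residue at $s=a$.
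\end{proof}

We now expand the product of \eqref{eq:expand} over all places. The terms are indexed by data $\xi$, each consisting of two disjoint finite sets of places $\Sigma$ and $R$ and, for each $x\in R$, an integer $j_x\ge1$ and a conjugacy class $\rho_x$. Put
\[
j(\xi)=\sum_{x\in R}j_x\deg x,\qquad\deg\xi=j(\xi)+d_0\deg\Sigma,\qquad\epsilon(\xi)=\prod_{x\in R}\epsilon_{j_x}(\rho_x).
\]
Let $N(\xi)$ be the left side of Theorem \ref{thm:main}, and $N^0(\xi)$ its main term, with $\mu_x=\mu_0$ on $\Sigma$ and $\mu_x=0$ outside $\Sigma\cup R$. Then
\[
N(d)=\sum_{\deg\xi=d}\epsilon(\xi)N(\xi),\qquad z_d=\sum_{\deg\xi=d}\epsilon(\xi)N^0(\xi).
\]
The sum of $\prod_{x\in\Sigma}P_{\mu_0}(q_x)$ over all $\Sigma$ of degree $n$ is $O(q^{ad_0n})$. By (C1), the Euler product formed from the $|\epsilon_j|$ converges at $s=a-\delta_0/2$. Therefore
\begin{equation}\label{eq:tail}
\sum_{\deg\xi=d,\ j(\xi)=j}|\epsilon(\xi)|\,N^0(\xi)\ll q^{ad-\delta_0j/2}.
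\end{equation}

\begin{prop}\label{prop:sum}
There are $\varepsilon,\delta>0$, independent of $F$, such that
\[
|N(d)-z_d|\ll q^{(a-\delta)d}+N^{\mathrm{tail}}(d),\qquad N^{\mathrm{tail}}(d)=\sum_{\deg\xi=d,\ j(\xi)>\varepsilon d}|\epsilon(\xi)|\,N(\xi).
\]
\end{prop}

\begin{proof}
By \eqref{eq:tail}, the terms of $z_d$ with $j(\xi)>\varepsilon d$ are negligible. Let $j(\xi)\le\varepsilon d$ and $\epsilon(\xi)\ne0$. Then $L\le q^{2\varepsilon d}$ by (C2). We also have $V\ge q^{(1-\varepsilon)d/d_0}$ and $V\le(\sharp\Gamma)^{\varepsilon d}N^0(\xi)$. Since $\sharp\Gamma\le q^{\log_2\sharp\Gamma}$, Theorem \ref{thm:main} gives $|N(\xi)-N^0(\xi)|\ll q^{-\delta d}N^0(\xi)$ for small $\varepsilon$ and $\delta$ not depending on $F$. We conclude by \eqref{eq:tail}.
\end{proof}

\section{Two families}\label{sec:examples}

\subsection{Groups of Lie type ordered by height}

\begin{thm}\label{thm:lie}
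Suppose that we are in case (I) with $Q>3$, and let $\bc=\bh$. Put $d_0=h^\vee-1$ and $a=2+1/d_0$. For every global function field $F$ with constant field $k$,
\[
N(d)=C(d)\,q^{ad}+O(q^{(a-\delta)d}),
\]
where $C(d)$ is the periodic function of Lemma \ref{lem:euler}.
\end{thm}

\begin{proof}
Take $\mu_0=\theta^\vee$. By Lemma \ref{lem:unique} and the minimality of $\theta^\vee$, we have $\epsilon_j=0$ for $j\le d_0$. For $j>d_0$,
\[
0\le\epsilon_j=\one_{\bh=j}\le\sum_{\langle\lambda,\mu\rangle=j}n_\mu.
\]
By Proposition \ref{prop:mass}, the sum of the right side over $S_{K,\Gamma}$ is $O(j^{\sharp I}q_K^{2j})$. This gives (C1), and (C2) is clear.

To bound $N^{\mathrm{tail}}(d)$, replace each $\epsilon_j$ by this upper bound. Apply Theorem \ref{thm:main} with $R=\emptyset$ to each resulting collection $(\mu_x)$: the count is $O(V)$. The upper bounds satisfy (C1) themselves, so \eqref{eq:tail} holds for them. Hence $N^{\mathrm{tail}}(d)\ll q^{(a-\delta_0\varepsilon/2)d}$, and Proposition \ref{prop:sum} applies.
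\end{proof}

For example, $a=2+1/(n-1)$ for $\SL_n(Q)$ and $\mathrm{SU}_n(Q)$, and $a=59/29$ for $E_8(Q)$.

\subsection{The groups $\SL_2(\FF_{2^e})$ ordered by discriminant}

We now work in case (II), with $e\ge3$ and $\kappa=\FF_{2^e}\subset k$. For $\rho\in S_{K,\Gamma}$, let $I_\rho$ be the image of inertia, and let $I^v$ be the images of the ramification groups in the upper numbering. The Artin conductor of the regular representation is
\[
\ba(\rho)=\sharp\Gamma\cdot\Delta(\rho),\qquad\Delta(\rho)=1-\frac1{\sharp I_\rho}+\int_0^\infty\Bigl(1-\frac1{\sharp I^v}\Bigr)dv.
\]
Here $\Delta(\rho)$ is the valuation of the different of the extension cut out by $\rho$ \cite{Ser79}. For a $\Gamma$-extension of $F$, the sum $\sum_x\ba(\rho|_{G_{F_x}})\deg x$ is the degree of its discriminant.

\begin{thm}\label{thm:disc}
Let $\bc=\ba$, and put $d_0=2(1-2^{-e})\,\sharp\Gamma$ and $a=(e+1)/d_0$. There is $q_0$, depending only on $e$, with the following property. For every global function field $F$ whose constant field contains $\kappa$ and has order $q\ge q_0$,
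\[
N(d)=C(d)\,q^{ad}+O(q^{(a-\delta)d}),
\]
where $C(d)$ is the periodic function of Lemma \ref{lem:euler}.
\end{thm}

The exponent is larger than the value $2/\sharp\Gamma$ which Malle's conjecture gives in the tame case. We call $\rho\in S_{K,\Gamma}$ \emph{principal} if $I_\rho$ is a Sylow $2$-subgroup and its only ramification jump is at $v=1$. Then $\ba(\rho)=d_0$. We first show that the principal representations dominate.

\begin{lem}\label{lem:dominant}
The principal representations have mass $q_K^e+O(q_K^{e-1})$. There is $\delta_0>0$ such that the non-principal $\rho$ with $\ba(\rho)=j\ge1$ have mass $O(j^eq_K^{(a-\delta_0)j-1-\delta_0})$.
\end{lem}

\begin{proof}
Put $a_r=(r+1)/(2(1-2^{-r}))$, so that $a_e=a\,\sharp\Gamma$. We have $a_1=a_2=2<a_3<a_4<\cdots$. There are $O(1)$ tamely ramified $\rho$. They have $\Delta\ge2/3$, so $aj>1$, and the bound holds for them.

\emph{Step 1: counting wild representations.} If $\rho$ is wild, its image lies in a unique Borel subgroup $\kappa\rtimes\kappa^\times$, since the wild inertia group fixes exactly one point of $\mathbb P^1(\kappa)$. So we may compute masses in this subgroup. There, $\rho$ is a character $\chi:G_K\to\kappa^\times$ together with a cocycle valued in $\kappa(\chi)$. Let $K'/K$ be the extension cut out by $\chi$. Let $G'$ be its Galois group, which has odd order, let $m$ be its ramification index, and let $\fp$ be the maximal ideal of $K'$.

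By local class field theory, the cocycle gives an equivariant homomorphism $u:(1+\fp)/(1+\fp)^2\to\kappa(\chi)$, which determines it up to $O(1)$ choices. For $v>0$, the group $I^v$ is the image of $1+\fp^{\lceil mv\rceil}$. The graded pieces of the source of $u$ are $\fp^n/\fp^{n+1}$ for odd $n$, and zero for even $n$.

Let $f$ be the order of $2$ modulo $m$. Write the restriction of $\chi$ to inertia as the $n_0$-th power of the character of $\fp/\fp^2$, and let $\Lambda$ be the set of fractions $n/m$ with $n\equiv2^in_0\pmod m$ for some $i$. Thus $\Lambda/\ZZ$ is a single orbit of size $f$ under doubling. Let $M\subset\kappa(\chi)$ be a $G'$-submodule. The eigencharacters of inertia on $M\otimes_{\FF_2}\bar k$ are the $f$ conjugates of $\chi$, with equal multiplicities. By Hilbert's Theorem 90,
\[
\sharp\Hom_{G'}(\fp^n/\fp^{n+1},M)=
\begin{cases}q_K^{(\dim_{\FF_2}M)/f}&(n/m\in\Lambda),\\1&(\text{otherwise}).\end{cases}
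\]
Let $r\le e$ be the dimension of the wild inertia group over $\FF_2$. Let $v_1\ge\dots\ge v_r>0$ be its jumps, counted with multiplicity. They lie in $\Lambda$, and $f$ divides $r$. Constructing $u$ one graded piece at a time, we find that there are $O(q_K^D)$ representations with given $\chi$ and given jumps, where
\[
D=\sum_{l=1}^r\phi(v_l),\qquad\phi(v)=\frac1f\,\sharp\{y\in\Lambda\cap(0,v]\mid my\text{ is odd}\}.
\]
The elements of $\Lambda$ with $my$ even form the set $2\Lambda$. So $f\phi(v)=\sharp(\Lambda\cap(v/2,v])$.

There are $2^e-1$ unramified characters $\chi$. Each has $2^e$ unramified cocycles, and hence $2^eq_K^e$ cocycles with no jump beyond $1$. All but $O(q_K^{e-1})$ of these are principal. This proves the first assertion.

\emph{Step 2: two bounds for $\phi$.} We claim that
\begin{equation}\label{eq:phi}
\phi(v)\le\frac{1+v}2\quad(v>0),\qquad\qquad1-\phi(v)>\frac23(1-v)\quad(0<v<1).
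\end{equation}
For $y\in\Lambda/\ZZ$, let $\beta_y$ be the fractional part $\{v/2-y\}$. The coset $y+\ZZ$ has $v/2+\beta_y-\{v-y\}$ points in $(v/2,v]$. Sum over $y$, and reindex the last term by $y\mapsto2y$. We get
\[
f\phi(v)=fv/2+\sum_y(\beta_y-\{2\beta_y\}).
\]
Each summand is at most $1/2$, which gives the first bound.

For the second, view $\Lambda/\ZZ$ as a cycle in $(0,1]$ under doubling. Then $\phi(v)$ is the proportion of the cycle lying in $(v/2,v]$. If $v\le1/4$, each point in this interval is followed by two points outside it. So $\phi(v)\le1/3$, which suffices.

Let $v>1/4$. If $y$ and its successor both lie in the interval, then the successor is $2y-1$, and the distance to $1$ doubles. So the longest run in the interval has a finite length $n$ with $(2^n-1)(1-v)<1$. Also $1-\phi(v)\ge1/(n+1)$. For $n\le1$, we have $1-\phi(v)\ge\frac12>\frac23(1-v)$. For $n\ge2$, we have $\frac23(1-v)<\frac2{3(2^n-1)}\le\frac1{n+1}$. This proves \eqref{eq:phi}.

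\emph{Step 3: comparison with the discriminant.} At each jump $v$,
\begin{equation}\label{eq:jump}
\phi(v)+\frac1r\le\Bigl(1+\frac1r\Bigr)\frac{1+v}2.
\end{equation}
This follows from \eqref{eq:phi} if $v\ge1$ or $r\ge3$, and in these cases the inequality is strict unless $v=1$. If $r\le2$, then $m\in\{1,3\}$. The only possible jump below $1$ is then $v=1/3$, with $r=2$ and $\phi(v)=1/2$, and \eqref{eq:jump} holds.

On the other hand, by Chebyshev's sum inequality,
\[
\Delta\ge\sum_{l=1}^r2^{-l}(1+v_l)\ge\frac{1-2^{-r}}r\sum_{l=1}^r(1+v_l),
\]
and the first inequality is strict if $m>1$. Summing \eqref{eq:jump} over the jumps gives $D+1\le a_r\Delta\le aj$. Equality throughout forces $r=e$, $m=1$ and all $v_l=1$, which means that $\rho$ is principal. In the same way, the first bound in \eqref{eq:phi} gives $D\le\frac e{e+1}aj$.

The last inequality handles large $j$, and only finitely many pairs $(D,j)$ remain. So $D+1\le(a-\delta_0)j-\delta_0$ for some $\delta_0>0$ and all non-principal $\rho$. There are $O(1)$ choices of $\chi$, and $O(j^e)$ choices of jumps for a given $j$.
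\end{proof}

Let $\mu_0$ be the coweight which is minuscule in each of the $e$ factors. Then $\langle2\lambda,\mu_0\rangle=e$ and $P_{\mu_0}(q_K)=(q_K+1)^e$.

\begin{lem}\label{lem:models}\leavevmode
\begin{enumerate}
\item For all $\rho$, we have $\bh(\rho)\le\ba(\rho)$.
\item If $\rho$ is principal, then $n_{\mu_0}(\rho)\ge1$.
\item If $n_{\mu_0}(\rho)\ge1$, then $\ba(\rho)$ is bounded in terms of $e$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E/K$ be the extension cut out by $\rho$. Lift the components of $\rho$ to homomorphisms $\rho_i:\Gal(E/K)\to\GL_2(\kappa)$ with $\rho_i=\rho_{i+1}^{(2)}$, indices being taken modulo $e$. Call $z\in E^2$ \emph{equivariant} for $\rho_i$ if $\gamma(z)=\rho_i(\gamma)^{-1}z$ for all $\gamma$. If each $h_i\in\GL_2(E)$ has equivariant columns, then $\rho=\rho_b$ with $b_i=h_i^{-1}h_{i+1}^{(2)}$. For $\omega\in\cO_E$ and $v\in\kappa^2$, the vector
\[
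z(\omega,v)=\sum_\gamma\gamma(\omega)\,\rho_i(\gamma)v
\]
is integral and equivariant.

(1) Let $(\omega_j)$ be an $\cO_K$-basis of $\cO_E$, with dual basis $(\omega_j^*)$ for the trace form. Then $\sum_j\omega_j^*z(\omega_j,v)=v$, and $\ord\omega_j^*\ge-\Delta$. So two of the vectors $z(\omega_j,v)$ form an integral matrix $h_i$ with $\ord\det h_i\le2\Delta$. Up to a scalar, $b_i$ is then an integral matrix whose determinant has valuation at most $6\Delta$. Hence $\bh(\rho)\le3e\Delta\le\ba(\rho)$.

(2) We may take $\rho_i$ upper triangular, with diagonal $(\chi_i,1)$ and $\chi_i$ unramified. There is an equivariant vector $(u_i,0)$ with $u_i$ a unit. Since $\Delta<2$, some $\omega\in\cO_E$ has trace $\varpi$. Then $z(\omega,(0,1))=(y_i,\varpi)$ with $y_i\in\cO_E$. Taking these two vectors as the columns of $h_i$, we get
\[
b_i=\begin{pmatrix}u_{i+1}^2/u_i&(y_{i+1}^2-\varpi y_i)/u_i\\0&\varpi\end{pmatrix}.
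\]
Thus $b\in C_{\mu_0}$.

(3) Let $\rho=\rho_b$, with each $b_i$ integral and $\ord\det b_i=1$. Regard $h_{i+1}^{(2)}=h_ib_i$ as equations in the $4e$ entries of the $h_i$. They define a finite flat complete intersection of rank $2^{4e}$ over $\cO_K$, whose Jacobian determinant is $\prod_i(\det b_i)^2$. Its discriminant therefore has valuation $2e\cdot2^{4e}$. One of the fields in its generic fiber contains $E$, which bounds $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
By Lemma \ref{lem:models} (2), the function $n_{\mu_0}-\one_{\text{principal}}$ is non-negative. By Proposition \ref{prop:mass} and Lemma \ref{lem:dominant}, its sum over $S_{K,\Gamma}$ is $O(q_K^{e-1})$. Together with the second part of Lemma \ref{lem:dominant}, this proves (C1). Condition (C2) follows from Lemma \ref{lem:models} (1) and the inequality $\langle\lambda,\mu_0\rangle\le d_0$. By Proposition \ref{prop:sum}, it remains to bound $N^{\mathrm{tail}}(d)$.

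Fix a regular $\rho^0$ whose discriminant has degree $d'$, and let $F^0/F$ be the corresponding extension. Its genus $g^0$ satisfies $2g^0=d'+O(1)$. Suppose that $\rho$ has the same restrictions as $\rho^0$ to all inertia groups, up to conjugacy. Then $\rho$ is unramified over $F^0$. The geometric fundamental group of a smooth proper curve of genus $g^0$ is topologically generated by $2g^0$ elements \cite[Exp.~X]{SGA1}. So $\rho$ factors through a fixed group with $d'+O(1)$ topological generators, and there are $O((\sharp\Gamma)^{d'})$ such $\rho$.

Now let $\deg\xi=d$ and $\epsilon(\xi)\ne0$. By Lemma \ref{lem:models} (3), every $\rho$ counted by $N(\xi)$ has discriminant of degree at most $A_3d$. Sort these $\rho$ by their local classes on $\Sigma$, and apply the bound just proved. The set $\Sigma\cup R$ has at most $d$ elements, and each local class has mass at least $1/\sharp\Gamma$. Hence
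\[
N(\xi)\ll(\sharp\Gamma)^{(A_3+1)d}N^0(\xi).
\]
By \eqref{eq:tail},
\[
N^{\mathrm{tail}}(d)\ll(\sharp\Gamma)^{(A_3+1)d}\,q^{(a-\delta_0\varepsilon/2)d}.
\]
The constants $A_3$, $\delta_0$ and $\varepsilon$ depend only on $e$. So this is $O(q^{(a-\delta_0\varepsilon/4)d})$ once $q$ is large in terms of $e$.
\end{proof}

\section{Concluding remarks and further problems}

Theorem \ref{thm:main} holds for every $Q$. The hypothesis $Q>3$ in Theorem \ref{thm:lie} enters only through the uniqueness of models in Lemma \ref{lem:unique}. The hypothesis on $q$ in Theorem \ref{thm:disc} enters only through the bound for $N^{\mathrm{tail}}$. We expect that both can be removed, but we have not proved this.

The discriminant was accessible for $\SL_2(\FF_{2^e})$ because its dominant ramification type fills almost all of one double coset $C_{\mu_0}$. In higher rank, the dominant type may occupy a subset of positive codimension. Our spectral argument does not reach such subsets when they occur at most of the ramified places.

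\begin{question}
Does \eqref{eq:MB} hold for all groups of Lie type when $\bc$ is the discriminant, or one of the functions $\mathbf v_\tau$ of \cite{WY15}?
\end{question}

The questions of \cite{WY17} on the duality of total masses for arbitrary representations in characteristic $p$ are not settled here. Our proofs use only the leading term of each local mass and a bound for the rest. It would be interesting to have a closed formula for $M(K,\Gamma,s\bh)$, and to know whether it satisfies a similar duality.

\begin{thebibliography}{CHH88}

\bibitem[Bha07]{Bha07} M.~Bhargava. Mass formulae for extensions of local fields, and conjectures on the density of number field discriminants. \emph{Int. Math. Res. Not.}, Art. ID rnm052, 2007.

\bibitem[BSW15]{BSW15} M.~Bhargava, A.~Shankar and X.~Wang. Geometry-of-numbers methods over global fields I: Prehomogeneous vector spaces. arXiv:1512.03035.

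\bibitem[BT87]{BT87} F.~Bruhat and J.~Tits. Groupes alg\'ebriques sur un corps local III. \emph{J. Fac. Sci. Univ. Tokyo}, 34:671--698, 1987.

\bibitem[BS91]{BS91} M.~Burger and P.~Sarnak. Ramanujan duals II. \emph{Invent. Math.}, 106:1--11, 1991.

\bibitem[COU01]{COU01} L.~Clozel, H.~Oh and E.~Ullmo. Hecke operators and equidistribution of Hecke points. \emph{Invent. Math.}, 144:327--351, 2001.

\bibitem[CHH88]{CHH88} M.~Cowling, U.~Haagerup and R.~Howe. Almost $L^2$ matrix coefficients. \emph{J. Reine Angew. Math.}, 387:97--110, 1988.

\bibitem[DY25a]{DY25a} R.~Darda and T.~Yasuda. The Batyrev--Manin conjecture for DM stacks II. arXiv:2502.07157.

\bibitem[DY25b]{DY25b} R.~Darda and T.~Yasuda. Counting torsors for wild abelian groups. Preprint, 2025.

\bibitem[DH71]{DH71} H.~Davenport and H.~Heilbronn. On the density of discriminants of cubic fields II. \emph{Proc. Roy. Soc. London Ser. A}, 322:405--420, 1971.

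\bibitem[Dri88]{Dri88} V.~G. Drinfeld. Proof of the Petersson conjecture for $\GL(2)$ over a global field of characteristic $p$. \emph{Funct. Anal. Appl.}, 22:28--43, 1988.

\bibitem[GMO08]{GMO08} A.~Gorodnik, F.~Maucourant and H.~Oh. Manin's and Peyre's conjectures on rational points and adelic mixing. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 41:385--437, 2008.

\bibitem[GS25]{GS25} F.~Gundlach and B.~Seguin. Counting two-step nilpotent wildly ramified extensions of function fields. arXiv:2502.18207.

\bibitem[Har69]{Har69} G.~Harder. Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern. \emph{Invent. Math.}, 7:33--54, 1969.

\bibitem[Har75]{Har75} G.~Harder. \"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III. \emph{J. Reine Angew. Math.}, 274/275:125--138, 1975.

\bibitem[HM79]{HM79} R.~Howe and C.~Moore. Asymptotic properties of unitary representations. \emph{J. Funct. Anal.}, 32:72--96, 1979.

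\bibitem[Ked07]{Ked07} K.~S. Kedlaya. Mass formulas for local Galois representations. \emph{Int. Math. Res. Not.}, Art. ID rnm021, 2007.

\bibitem[Lag15]{Lag15} T.~Lagemann. Distribution of Artin--Schreier--Witt extensions. \emph{J. Number Theory}, 148:288--310, 2015.

\bibitem[LL25]{LL25} A.~Landesman and I.~Levy. Homological stability for Hurwitz spaces and applications. Preprint, 2025.

\bibitem[Lan71]{Lan71} R.~P. Langlands. \emph{Euler products}. Yale University Press, 1971.

\bibitem[Mac71]{Mac71} I.~G. Macdonald. \emph{Spherical functions on a group of $p$-adic type}. Ramanujan Institute, Madras, 1971.

\bibitem[Mal04]{Mal04} G.~Malle. On the distribution of Galois groups II. \emph{Experiment. Math.}, 13:129--135, 2004.

\bibitem[Nor94]{Nor94} M.~V. Nori. Unramified coverings of the affine line in positive characteristic. In \emph{Algebraic geometry and its applications}, pages 209--212. Springer, 1994.

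\bibitem[PR09]{PR09} G.~Pappas and M.~Rapoport. $\Phi$-modules and coefficient spaces. \emph{Mosc. Math. J.}, 9:625--663, 2009.

\bibitem[San25]{San25} T.~Santens. The leading constant in Malle's conjecture over function fields. arXiv:2512.12838.

\bibitem[Seg26]{Seg26} B.~Seguin. Twisted Artin--Schreier theory I: $(C_p\rtimes C_{p-1})$-extensions of local function fields. arXiv:2610.21871.

\bibitem[Ser79]{Ser79} J.-P. Serre. \emph{Local fields}. Springer, 1979.

\bibitem[SGA1]{SGA1} A.~Grothendieck. \emph{Rev\^etements \'etales et groupe fondamental}. Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Ste68]{Ste68} R.~Steinberg. \emph{Endomorphisms of linear algebraic groups}. Mem. Amer. Math. Soc. 80, 1968.

\bibitem[TY26]{TY26} J.~Tavernier and T.~Yasuda. The McKay correspondence and local heights for wild-by-tame split metacyclic groups. arXiv:2605.04697.

\bibitem[WY15]{WY15} M.~M. Wood and T.~Yasuda. Mass formulas for local Galois representations and quotient singularities I: a comparison of counting functions. \emph{Int. Math. Res. Not.}, 2015.

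\bibitem[WY17]{WY17} M.~M. Wood and T.~Yasuda. Mass formulas for local Galois representations and quotient singularities II: dualities and resolution of singularities. \emph{Algebra Number Theory}, 11:817--840, 2017.

\end{thebibliography}

\end{document}
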